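# Optimal Distributed Estimation of Bilinear Quantum Properties

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines how many copies of two unknown quantum states are needed to estimate $\operatorname{tr}[W(\rho\otimes\sigma)]$, for an arbitrary observable with $\|W\|\le1$, when the states are held by parties who can exchange only classical messages. We construct an unbiased estimator from (i) a classical shadow of one state, (ii) a pilot estimate of the other that is accurate in the directions used by $W$, and (iii) a second round in which each party measures an observable determined by the other's estimate. For every $W$ it needs $O(\sqrt d/\varepsilon+1/\varepsilon^2)$ copies, where $d$ is the smaller dimension. This is optimal in the worst case and quadratically better in $d$ than classical shadows. It answers a question of Anshu, Landau and Liu: no bilinear property is harder than the inner product. We then ask which resources the square-root rate requires. Without any quantum memory, $O(\sqrt d\log d/\varepsilon^4)$ single-copy measurements suffice for every $W$ on two $d$-dimensional systems. If in addition communication is one-way, the worst-case cost is $\Theta(d/\varepsilon^2)$.

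**Keywords:** Distributed Estimation, Quantum Learning, Classical Shadows, Single-Copy Measurements, Bias Correction

## 1 Introduction

Many quantities of interest in quantum information are bilinear in a pair of states. Examples are the inner product $\operatorname{tr}(\rho\sigma)$ used to compare two devices [10], the purity $\operatorname{tr}\rho^2$, and the quantities $\operatorname{tr}(O\rho^2)$ used in error mitigation. Each has the form $\operatorname{tr}[W(\rho\otimes\sigma)]$, and each can be estimated from $O(1/\varepsilon^2)$ copies if $W$ can be measured directly. Often it cannot, because the states are in different laboratories or because one copy cannot be stored while the next is prepared.

Anshu, Landau and Liu [3] showed that with local operations and classical communication (LOCC) the inner product takes $\Theta(\sqrt d/\varepsilon+1/\varepsilon^2)$ copies, whatever the pattern of communication and the type of local measurement. They asked whether this rate, and its insensitivity to the model, are special to the inner product. They also proposed the general problem of estimating $\operatorname{tr}[W(\rho\otimes\sigma)]$. Extending optimal purity estimation to broad classes of nonlinear properties has likewise been raised as an open problem for single-copy measurements [9].

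The general problem presents three difficulties. First, the known square-root protocols are built around the swap operator and its unitary symmetry, which a general $W$ lacks. Second, classical shadows [14] apply to every $W$ but use order $d$ copies. Third, a party who knew $\sigma$ could tell the other what to measure, but learning $\sigma$ takes far more than $\sqrt d$ copies.

We address these difficulties with a *cross-corrected* estimator. Each party forms a rough estimate of its own state, and each then measures the observable that would be ideal if the other's estimate were exact. After a plug-in term is subtracted, the two rough estimates enter the error only through their product. The parties use different kinds of estimate, chosen so that one is accurate in exactly the norm that governs the variance of the other. Theorem 3.1 shows that the variance is at most $2/n+12d/n^2$, from $2n$ copies per party. Table 1 compares this with earlier results.

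| Target | Resources | Copies | Source |
|---|---|---|---|
| $\operatorname{tr}(\rho\sigma)$ | LOCC | $\Theta(\sqrt d/\varepsilon+1/\varepsilon^2)$ | [3] |
| $\operatorname{tr}(M\rho M\sigma)$, pure states | LOCC | $O(\Vert M\Vert_F/\varepsilon+1/\varepsilon^2)$ | [4] |
| $\operatorname{tr}(O\rho^2)$ | single-copy | $\tilde O(\sqrt d/\varepsilon+1/\varepsilon^2)$ | [9] |
| any $W$ | single-copy, no interaction | $O(d/\varepsilon^2)$ | [14] |
| **any $W$** | LOCC | $\Theta(\sqrt d/\varepsilon+1/\varepsilon^2)$ | Corollary 3.2 |
| **any $W$** | single-copy, two-way | $O(\sqrt d\log d/\varepsilon^4)$ | Theorem 4.2 |
| **any $W$** | single-copy, one-way | $\Theta(d/\varepsilon^2)$ | Proposition 4.1 |

*Table 1: Copies needed for additive error $\varepsilon$ on $d$-dimensional states. Observables have norm at most one. Lower bounds in the rows marked "any $W$" are for the worst case over $W$.*

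The estimator uses two-way communication and one collective local measurement, so two further questions arise. Is the interaction needed? Is the quantum memory needed? We show that the two cannot both be removed, but that memory alone can be, at the cost of a factor $\log d$ at fixed accuracy. Consequently, up to that factor, no two-copy observable gives joint measurements a larger advantage over single-copy measurements than the swap test does. All results concern the number of copies. Our measurements depend on $W$, and we do not claim that they can be implemented efficiently.

The paper relates to three lines of work: (i) distributed and single-copy estimation of particular nonlinear properties [2, 3, 4, 8, 9, 16, 17, 18]; (ii) simultaneous estimation of many linear properties [1, 13, 14, 15]; and (iii) bias corrections whose remainder is a product of errors. The first line treats inner products, moments and their weighted versions. We know of no earlier bound sublinear in $d$ for general $W$.

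From the second line we take both first-stage estimators. One is the classical shadow [14]. The other rests on the near-optimality of the pretty good measurement [6, 19] and on a minimax argument, a combination used for shadow tomography in [13, 15]. From the third line we take the three-term correction. It appears for panel counterfactuals in Athey, Imbens, Qu and Viviano [5], for classical distributed estimation in Gopalan et al. [12], and for purity in Lee and Wadhwa [16]. Our single-copy proof also uses the entropy-conditioning argument of [7, 20] and antithetic telescoping from multilevel Monte Carlo [11].

Section 2 gives the set up and the estimator, and Section 3 establishes its optimality. Section 4 examines the roles of interaction and memory. Section 5 covers more parties and higher degrees, and Section 6 concludes. Proofs are in Section 7.

## 2 The Cross-Corrected Estimator

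### 2.1 Set Up and Estimand

Alice holds copies of a state $\rho$ on $\mathbb C^{d_A}$ and Bob holds copies of a state $\sigma$ on $\mathbb C^{d_B}$. The states are arbitrary and the parties share no entanglement. A *collective* measurement acts jointly on several of one party's copies. A *single-copy* protocol measures each copy separately, with a POVM that may depend on earlier outcomes and messages.

Fix a Hermitian $W$ with operator norm $\|W\|\le1$. For Hermitian $X,Y$ write
$$f(X,Y)=\operatorname{tr}[W(X\otimes Y)].$$
The estimand is $f(\rho,\sigma)$. A protocol has *accuracy $\varepsilon$* if, for every pair of states, its error is at most $\varepsilon$ with probability at least $2/3$.

Define local observables $W_A(Y)$ and $W_B(X)$ by
$$f(X,Y)=\operatorname{tr}[X\,W_A(Y)]=\operatorname{tr}[Y\,W_B(X)].$$
They have norm at most one when their argument is a state. Let $(F_i)$ be a Frobenius-orthonormal basis of Alice's Hermitian matrices and expand $W=\sum_iF_i\otimes G_i$. Then
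$$\|W_A(Y)\|_F^2=\sum_i(\operatorname{tr}G_iY)^2,\qquad \sum_iG_i^2=\operatorname{tr}_AW^2. \tag{1}$$
We call $D_W=\|\operatorname{tr}_AW^2\|\le d_A$ the *effective dimension* of $W$.

### 2.2 The Estimator

**Algorithm 1** (two rounds, $2n$ copies per party).

1. Alice forms an estimate $\hat\rho$ from $n$ copies, and Bob forms an estimate $\tilde\sigma$ from $n$ copies. They exchange the results.
2. Alice measures $W_A(\tilde\sigma)$ on $n$ fresh copies and computes the average outcome $\hat a$. Bob measures $W_B(\hat\rho)$ on $n$ fresh copies and computes the average outcome $\hat b$.
3. They report $\hat f=\hat a+\hat b-f(\hat\rho,\tilde\sigma)$.

Write $e_A=\hat a-f(\rho,\tilde\sigma)$ and $e_B=\hat b-f(\hat\rho,\sigma)$ for the second-round noise. By bilinearity,
$$\hat f-f(\rho,\sigma)=e_A+e_B-f(\hat\rho-\rho,\ \tilde\sigma-\sigma). \tag{2}$$
Neither first-stage estimate has to be close to its target in trace distance. Only the last term of (2), and the second-round noise, have to be small.

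### 2.3 Choice of the First-Stage Measurements

Alice uses a classical shadow. Its variance in any direction is governed by the Frobenius norm.

**Lemma 2.1 (Shadow, [14]).** *From $n$ single-copy measurements with finitely many outcomes, one can form a Hermitian $\hat\rho$ with $\mathbb E\hat\rho=\rho$ and*
$$\operatorname{Var}(\operatorname{tr}A\hat\rho)\le\frac3n\|A\|_F^2\quad\text{for every Hermitian }A. \tag{3}$$
*Moreover, with $\xi_i=\operatorname{tr}F_i(\hat\rho-\rho)$, any Hermitian matrices $H_i$ satisfy*
$$\mathbb E\Big(\sum_i\xi_iH_i\Big)^2\preceq\frac3n\sum_iH_i^2. \tag{4}$$

By (2) and (3), Bob's task is to make $\|W_A(\tilde\sigma-\sigma)\|_F$ small. By (1), this means estimating all the $G_i$ with small total squared error. A collective measurement does so almost as well as if each $G_i$ had its own $n$ copies.

**Lemma 2.2 (Pilot).** *Let $G_1,\dots,G_m$ be Hermitian, let $V=\sum_iG_i^2$, and let $\eta>0$. There is a measurement on $n$ copies with finitely many outcomes, each labelled by a state $\tilde\sigma$, such that for every state $\sigma$,*
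$$\mathbb E\sum_i\big(\operatorname{tr}G_i(\tilde\sigma-\sigma)\big)^2\le\frac2n\operatorname{tr}[V(\sigma+\eta I)].$$

Lemma 2.2 is a worst-case form of the factor-two bound of Mishra, Lami and Wilde [19] (see also [13, 15]), and we claim no novelty for it. Bob applies it to the $G_i$ in (1) with $\eta=1/(2d_B)$, which gives
$$\mathbb E\|W_A(\tilde\sigma-\sigma)\|_F^2\le3D_W/n. \tag{5}$$

## 3 Formal Analysis

### 3.1 Variance and optimality

**Theorem 3.1 (Variance of the cross-corrected estimator).** *For every Hermitian $W$ with $\|W\|\le1$ and all states $\rho,\sigma$, Algorithm 1 is unbiased and*
$$\operatorname{Var}\hat f\le\frac2n+\frac{12D_W}{n^2}.$$

*Proof.* See Section 7.2. ∎

The first term is the cost of measuring a known observable. The second is the cost of not knowing which observable to measure. It is of order $n^{-2}$ and does not involve Bob's dimension.

By Chebyshev's inequality, $n\ge\max\{12/\varepsilon^2,\,9\sqrt{D_W}/\varepsilon\}$ gives accuracy $\varepsilon$. Either party may take Alice's role. Conversely, the main theorem of [3] states that every LOCC protocol for $\operatorname{tr}(\rho\sigma)$ in dimension $d$ needs $\Omega(\max\{\sqrt d/\varepsilon,1/\varepsilon^2\})$ copies, even with collective measurements and unlimited interaction. Taking $W$ to be the swap on two $d$-dimensional subspaces gives the following.

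**Corollary 3.2 (Optimal rate).** *Let $d=\min(d_A,d_B)\ge2$, and let $\varepsilon$ be below a sufficiently small absolute constant. The number of copies needed for accuracy $\varepsilon$ under LOCC, maximized over $\|W\|\le1$, is $\Theta(\sqrt d/\varepsilon+1/\varepsilon^2)$.*

### 3.2 Comparison with existing estimators

Take $d_A=d_B=d$. The plug-in estimator with a shadow on each side has variance $O(d/n+d^2/n^2)$. Adding the second round removes the term $d/n$. However, a shadow $\hat\sigma$ guarantees only $\mathbb E\|W_A(\hat\sigma-\sigma)\|_F^2=O(d^2/n)$, so the term $d^2/n^2$ remains. The pilot replaces this guarantee by (5), which saves the remaining factor $d$.

The theorem also adapts to structure in $W$. Let $\mathbb S$ be the swap and let $M$ be Hermitian with $\|M\|\le1$. For $W=(M\otimes M)\mathbb S$ we have $f=\operatorname{tr}(M\rho M\sigma)$ and $D_W\le\|M\|_F^2$. Hence $O(\|M\|_F/\varepsilon+1/\varepsilon^2)$ copies suffice for mixed states, as [4] showed for pure states.

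## 4 Drivers of the Square-Root Rate

### 4.1 The Role of Two-Way Communication

For the inner product, nonadaptive single-copy measurements are already optimal [3]. This feature does not extend to general observables.

**Proposition 4.1.** *Consider one-way protocols on $\mathbb C^d\otimes\mathbb C^d$ in which the sender measures one copy at a time. For every $\|W\|\le1$, $O(d/\varepsilon^2)$ copies suffice. If $d$ is divisible by four, there is a $W$ with $\|W\|=1$ for which every such protocol, in either direction, needs at least $d/(6480\varepsilon^2)$ copies when $\varepsilon\le1/6$. With two-way communication, the same $W$ needs only $O(1/\varepsilon^2)$ single-copy measurements.*

*Proof.* See Section 7.3. The lower bound adapts the argument of [8, 14]. ∎

### 4.2 The Role of Collective Measurements

Bob's pilot is the only collective measurement in Algorithm 1. A longer exchange can replace it.

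**Theorem 4.2 (Single-copy measurements).** *Let $d\ge2$, $d_A,d_B\le d$ and $\varepsilon\in(0,1)$. For every Hermitian $W$ with $\|W\|\le1$, there is a single-copy LOCC protocol of accuracy $\varepsilon$ that uses $O(\sqrt d\,\log d/\varepsilon^4)$ copies.*

*Proof.* See Section 7.4. ∎

The proof fixes a prior and measures until one more outcome says little about fresh copies of $\sigma$. It then splits the remaining uncertainty about $\sigma$ into directions of low and of high posterior variance. In the low-variance directions, the posterior mean serves as the pilot. The high-variance directions are not learned at all, and the main step is to show that they contribute little to $f$.

One experimenter with copies of a single state can play both roles.

**Corollary 4.3.** *At any fixed accuracy, every quadratic property $\operatorname{tr}(W\rho^{\otimes2})$ with $\|W\|\le1$ can be estimated from $O(\sqrt d\log d)$ adaptive single-copy measurements.*

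Estimating purity to small constant error requires $\Omega(\sqrt d)$ such measurements [8]. The corollary is therefore optimal in $d$ up to the logarithm. We do not claim that the power $\varepsilon^{-4}$ is optimal.

## 5 Extensions

### 5.1 Estimation with several parties

The correction in (2) can be applied recursively.

**Theorem 5.1.** *Suppose party $l\in\{1,\dots,k\}$ holds copies of a state $\rho_l$ on $\mathbb C^{d_l}$. For every Hermitian $W$ with $\|W\|\le1$, there is an LOCC protocol that uses at most $2^{k-1}n$ copies per party and estimates $\operatorname{tr}[W(\rho_1\otimes\cdots\otimes\rho_k)]$ with mean squared error at most*
$$\frac{3\cdot48^{k-1}}n\prod_{l<k}\Big(1+\frac{d_l}n\Big).$$

*Proof.* See Section 7.5. ∎

For fixed $k$ and dimensions at most $d$, this gives $O(d^{1-1/k}\varepsilon^{-2/k}+\varepsilon^{-2})$ copies. We do not know whether this is tight for $k\ge3$.

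### 5.2 Higher degree in one state

Theorem 3.1 does not involve $d_B$, so Bob may treat $\sigma^{\otimes t}$ as his state. Every $\operatorname{tr}[W(\rho\otimes\sigma^{\otimes t})]$ with $\|W\|\le1$ can thus be estimated from $O(\sqrt{d_A}/\varepsilon+1/\varepsilon^2)$ copies of $\rho$ and $t$ times as many copies of $\sigma$.

## 6 Conclusion

The copy complexity of the distributed inner product is also the worst-case copy complexity of all bounded bilinear properties. Two rounds attain it, by pairing a shadow with a pilot so that their errors multiply.

There are two broader lessons. First, the square-root rate does not depend on the symmetry of the swap, and at fixed accuracy it survives the loss of quantum memory up to a logarithm. Second, the freedom to dispense with memory and interaction together is not general: some observables then cost order $d$ copies.

Several questions are left open. One is whether single-copy measurements attain $\sqrt d/\varepsilon+1/\varepsilon^2$ for every $W$. Another is the optimal rate for one-way protocols with a collective sender, and for three or more parties. A last one is to find classes of observables for which the measurements can be implemented efficiently.

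## References

[1] S. Aaronson. Shadow tomography of quantum states. STOC 2018.

[2] D. Aharonov, J. Cotler, X.-L. Qi. Quantum algorithmic measurement. *Nature Communications* 13, 2022.

[3] A. Anshu, Z. Landau, Y. Liu. Distributed quantum inner product estimation. STOC 2022. arXiv:2111.03273.

[4] S. Arunachalam, L. Schatzki. Distributed inner product estimation with limited quantum communication. arXiv:2410.12684.

[5] S. Athey, G. Imbens, Z. Qu, D. Viviano. Triply robust panel estimators. arXiv:2508.21536.

[6] H. Barnum, E. Knill. Reversing quantum dynamics with near-optimal quantum and classical fidelity. *Journal of Mathematical Physics* 43, 2002.

[7] F. Brandão, A. Harrow. Quantum de Finetti theorems under local measurements with applications. STOC 2013.

[8] S. Chen, J. Cotler, H.-Y. Huang, J. Li. Exponential separations between learning with and without quantum memory. FOCS 2021.

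[9] Z. Du, Y. Tang, A. Elben, I. Roth, J. Eisert, Z. Liu. Optimal randomized measurements for a family of non-linear quantum properties. arXiv:2505.09206.

[10] A. Elben et al. Cross-platform verification of intermediate scale quantum devices. *Physical Review Letters* 124, 2020.

[11] M. Giles. Multilevel Monte Carlo methods. *Acta Numerica* 24, 2015.

[12] P. Gopalan, R. Meka, P. Raghavendra, M. Singhal, A. Wigderson. The communication complexity of distributed estimation. arXiv:2511.21015.

[13] S. Grewal, A. Pelecanos, J. Spilecki, E. Tang, J. Wright. Pretty good shadow tomography. arXiv:2610.06781.

[14] H.-Y. Huang, R. Kueng, J. Preskill. Predicting many properties of a quantum system from very few measurements. *Nature Physics* 16, 2020.

[15] F. G. Jeronimo, Q. Huang, L. Liu. Dimension-free polylogarithmic quantum shadow tomography. arXiv:2608.06345.

[16] J. Lee, C. Wadhwa. Optimal purity estimation with incoherent measurements. arXiv:2609.40248.

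[17] Z. Li, D. Chen, D. Qin, Y. Yang, Y. Zhou. Quantum nonlinear properties from a single measurement setting. arXiv:2605.09958.

[18] Z. Liu. Optimal single-copy estimation of quantum state moments. arXiv:2609.37781.

[19] H. K. Mishra, L. Lami, M. M. Wilde. Near-optimal performance of square-root measurement for general score functions and quantum ensembles. arXiv:2505.20447.

[20] P. Raghavendra, N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. SODA 2012.

## 7 Proofs

### 7.1 General notation

Logarithms are natural unless marked, inverses are taken on supports, and $C$ denotes absolute constants. We write $\mathrm{KL}$ for classical or quantum relative entropy, and use its convexity and its monotonicity under measurement. All priors have finite support.

For a state $\pi$ and Hermitian $X,Y$ supported on the support of $\pi$, put
$$[X,Y]_\pi=\operatorname{tr}(X\pi^{-1/2}Y\pi^{-1/2}).$$
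Let $G$ be Hermitian. Apply Cauchy–Schwarz to $\pi^{1/4}G\pi^{1/4}$ and $\pi^{-1/4}X\pi^{-1/4}$, and use $\operatorname{tr}(G\pi^{1/2}G\pi^{1/2})\le\operatorname{tr}(\pi G^2)$. This gives
$$(\operatorname{tr}GX)^2\le\operatorname{tr}(\pi G^2)\,[X,X]_\pi. \tag{6}$$

Given a prior $\mu$ and states $\tau_\theta$ with mean $\bar\tau$, the *pretty good measurement* has effects $\mu(\theta')\bar\tau^{-1/2}\tau_{\theta'}\bar\tau^{-1/2}$, completed arbitrarily on the kernel of $\bar\tau$. The true index $\theta$ and the outcome $\theta'$ have joint law
$$P(\theta,\theta')=\mu(\theta)\mu(\theta')\,[\tau_\theta,\tau_{\theta'}]_{\bar\tau}. \tag{7}$$
Both marginals equal $\mu$.

### 7.2 Main theorem

**Proof of Lemma 2.1.** Write $d=d_A$. By Carathéodory's theorem, there is a finitely supported law $p$ on unit vectors under which $(vv^*)^{\otimes3}$ has its Haar mean. Measure each copy with the effects $d\,p(v)vv^*$, and let $\hat\rho$ be the average of the matrices $X=(d+1)vv^*-I$. The Haar moment formulas give $\mathbb EX=\rho$ and, for traceless Hermitian $A$,
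$$\mathbb E(\operatorname{tr}AX)^2=\frac{d+1}{d+2}\big(\operatorname{tr}A^2+2\operatorname{tr}\rho A^2\big)\le3\|A\|_F^2.$$
Since $\operatorname{tr}X=1$, (3) follows for all $A$. Thus the covariance matrix of $(\xi_i)$ is at most $3I/n$. Diagonalize it by a real orthogonal change of basis. Such a change preserves $\sum_iH_i^2$, which gives (4). ∎

**Proof of Lemma 2.2.** We may assume $V\ne0$. Fix a prior on states $\sigma_\theta$ with mean $\bar\sigma$. Apply the pretty good measurement to $\tau_\theta=\sigma_\theta^{\otimes n}$ and output $\sigma_{\theta'}$.

For a Hermitian $G$, put $g=\operatorname{tr}G\sigma_\theta$, $g'=\operatorname{tr}G\sigma_{\theta'}$ and $X=\mathbb E[g\tau_\theta]$. Let $\bar G$ be the average of $G$ over the $n$ tensor factors. Then
$$\operatorname{tr}\bar GX=\mathbb Eg^2,\qquad\operatorname{tr}\bar\tau\bar G^2\le\mathbb Eg^2+\frac1n\operatorname{tr}\bar\sigma G^2,\qquad[X,X]_{\bar\tau}=\mathbb Egg',$$
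the last by (7). By (6) and the arithmetic–geometric mean inequality,
$$2\,\mathbb Eg^2\le\mathbb Eg^2+\frac1n\operatorname{tr}\bar\sigma G^2+\mathbb Egg'.$$
Hence $\mathbb E(g-g')^2=2(\mathbb Eg^2-\mathbb Egg')\le\frac2n\operatorname{tr}\bar\sigma G^2$.

The measurement does not depend on $G$, so we may sum over the $G_i$. For every prior, some measurement therefore has a risk function $r$ with $\mathbb E[r(\sigma)-\frac2n\operatorname{tr}V\sigma]\le0$. Apply Lemma 7.2 to these differences, with $c=0$ and $c'=2\eta\operatorname{tr}V/n$. ∎

**Proof of Theorem 3.1.** Given the first round, $e_A$ and $e_B$ are independent and centered. Given $\tilde\sigma$, the last term of (2) is centered, because $\hat\rho$ is unbiased and independent of $\tilde\sigma$. So $\hat f$ is unbiased and the three terms in (2) are uncorrelated.

Since $\tilde\sigma$ is a state, $\mathbb Ee_A^2\le1/n$. Since $W_B(\hat\rho)=W_B(\rho)+\sum_i\xi_iG_i$, (4) gives
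$$\mathbb Ee_B^2\le\frac1n\,\mathbb E\operatorname{tr}[\sigma W_B(\hat\rho)^2]\le\frac1n\Big(1+\frac{3D_W}n\Big).$$
Finally, (3) and (5) give
$$\mathbb Ef(\hat\rho-\rho,\tilde\sigma-\sigma)^2\le\frac3n\,\mathbb E\|W_A(\tilde\sigma-\sigma)\|_F^2\le\frac{9D_W}{n^2}.$$
Adding the three bounds proves the theorem. ∎

### 7.3 Proof of Proposition 4.1

For the upper bound, report $\hat b$ alone. It is unbiased, and by (3) and (4) its variance is at most $3d/n+(1+3d/n)/n$.

For the lower bound, put $m=d/2$ and write $\mathbb C^d=\mathbb C^m\oplus\mathbb C^m$. Let the matrices $R_j$ of Lemma 7.5 act on the first summand, and let $(e_j)$ be an orthonormal basis of the second. Set
$$W=\sum_{j=1}^m\big(R_j\otimes e_je_j^*+e_je_j^*\otimes R_j\big).$$
The terms have orthogonal supports, so $\|W\|=1$. With two-way communication, each half of the sum has an unbiased estimate in $[-1,1]$ from one pair of copies: one party measures $j$ and the other measures $R_j$.

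By symmetry, let Alice be the sender. Give Bob the state $e_je_j^*$. Give Alice either $I/m$ or $(I+3\varepsilon R_j)/m$ on the first summand, so that $f$ is $0$ or $3\varepsilon$. Let $P_0$ and $P_j$ be the corresponding laws of her record, including any shared randomness. Accuracy $\varepsilon$ forces their total variation distance to be at least $1/3$. By Pinsker's inequality, $\mathrm{KL}(P_0\|P_j)\ge2/9$ for every $j$.

At any step, let $E$ be the observed effect, compressed to the first summand, and put $x_j=\operatorname{tr}(R_jE)/\operatorname{tr}E$. The likelihood ratio of that step is $1+3\varepsilon x_j$. Under $P_0$, each $x_j$ has conditional mean zero, and $\sum_jx_j^2\le80$. Since $-\log(1+u)\le-u+u^2$ for $|u|\le1/2$, the chain rule over $n$ steps gives
$$\frac{2m}9\le\sum_j\mathrm{KL}(P_0\|P_j)\le720\,n\varepsilon^2.$$
Hence $n\ge d/(6480\varepsilon^2)$. ∎

### 7.4 Proof of Theorem 4.2

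We use the loss $\min\{1,|\hat f-f|/\varepsilon\}$. By Lemma 7.2, it suffices to achieve expected loss at most $1/4$ under each prior on pairs $\theta=(\rho,\sigma)$, with a copy budget that does not depend on the prior. Some protocol then has expected loss at most $1/3$ at every pair, and hence accuracy $\varepsilon$.

Let $\delta\in(0,1/2)$ be a small constant multiple of $\varepsilon$, and set
$$\lambda=\log(2d),\qquad n=\lceil\lambda\sqrt d/\delta^4\rceil,\qquad J=\lceil\log_2n\rceil,$$
$$\alpha=\lambda/n,\qquad\beta=\alpha/\delta^2,\qquad\gamma=\lambda\beta/\delta^4,\qquad h=16\beta/\gamma^2.$$
These choices give
$$\beta/\gamma\le\delta^4,\qquad\gamma d/n\le\delta^2,\qquad h\alpha=16\delta^{10}/\lambda^2,\qquad J+1\le C\lambda/\delta. \tag{8}$$

**Step 1: the learning stage.** Let $\mu$ be the current posterior, with means $\bar\rho$ and $\bar\sigma$. Call $\phi\succeq0$ a *normalized effect* if $\operatorname{tr}\bar\sigma\phi=1$. After Bob observes an effect proportional to $\phi$, the posterior mean of $\sigma$ is
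$$\bar\sigma_\phi=\mathbb E_\mu[\operatorname{tr}(\phi\sigma)\,\sigma].$$
For a unit vector $v$ in the support of $\bar\sigma$, put $\phi_v=vv^*/(v^*\bar\sigma v)$. Choose a maximal orthonormal family of such vectors with $\mathrm{KL}(\bar\sigma_{\phi_v}\|\bar\sigma)>\beta$. Let $\Pi$ project onto their orthogonal complement within the support of $\bar\sigma$. Every normalized effect supported on $\Pi$ is a convex combination of effects $\phi_v$ with $v$ in the range of $\Pi$. By maximality and convexity,
$$\mathrm{KL}(\bar\sigma_\phi\|\bar\sigma)\le\beta\quad\text{for every normalized effect }\phi\text{ supported on }\Pi. \tag{9}$$

In one *learning step*, Bob measures a copy in an orthonormal basis extending the chosen family. Alice applies to one copy the pretty good measurement for the states $\rho_\theta$ under $\mu$. They exchange outcomes and update $\mu$. On an outcome of prior probability zero they stop and report $0$.

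The parties perform $t$ learning steps, with $t$ uniform on $\{0,\dots,n-1\}$. From now on $\mu$, $\bar\rho$, $\bar\sigma$ and $\Pi$ refer to the resulting posterior. We write $\mathbb E_\mu$ for expectation given the learning stage, and $\mathbb E$ for the overall expectation.

Let $\theta'$ be the outcome Alice would obtain in one more step. Define
$$\chi_q=\mathbb E_\mu\,\mathrm{KL}\big(\mathbb E_\mu[\sigma^{\otimes q}\mid\theta']\ \big\|\ \mathbb E_\mu\sigma^{\otimes q}\big),\qquad w=\operatorname{tr}[\bar\sigma(I-\Pi)].$$
The von Neumann entropy of the posterior mean of $\sigma^{\otimes q}$ lies in $[0,q\log d]$. Conditioning on Alice's next outcome lowers it by $\chi_q$ on average. For $q=1$, conditioning on Bob's next outcome lowers it by at least $\beta w$ on average. By concavity of entropy, conditioning on both outcomes lowers it at least as much as conditioning on either. Telescoping over $n$ steps and averaging over $t$ gives
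$$\mathbb E\chi_q\le q\alpha\quad\text{for all }q\ge1,\qquad\mathbb Ew\le\alpha/\beta=\delta^2. \tag{10}$$

**Step 2: splitting the posterior uncertainty.** Let $s=\Pi\bar\sigma\Pi$, and let $\mathcal V$ be the real space of Hermitian matrices supported on $\Pi$. (If $\Pi=0$, all the matrices below vanish.) On $\mathcal V$ define an inner product and a covariance form,
$$\langle S,T\rangle=\operatorname{Re}\operatorname{tr}(sST),\qquad\Gamma(S,T)=\operatorname{Cov}_\mu(\operatorname{tr}S\sigma,\operatorname{tr}T\sigma).$$
The associated norm satisfies $|T|^2=\operatorname{tr}\bar\sigma T^2$. Let $Q$ be the orthogonal projection of $\mathcal V$ onto the span of the eigenvectors of $\Gamma$ with eigenvalue above $\gamma$. Define $\sigma^{\rm hi},\sigma^{\rm lo}\in\mathcal V$ by requiring, for all $T\in\mathcal V$,
$$\operatorname{tr}T\sigma^{\rm hi}=\operatorname{tr}[(QT)(\sigma-\bar\sigma)],\qquad\operatorname{tr}T\sigma^{\rm lo}=\operatorname{tr}[(T-QT)(\sigma-\bar\sigma)]. \tag{11}$$
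Then $\Pi\sigma\Pi=s+\sigma^{\rm lo}+\sigma^{\rm hi}$, so
$$f(\rho,\sigma)=f(\rho,s+\sigma^{\rm lo})+f(\rho,\sigma^{\rm hi})+f(\rho,\sigma-\Pi\sigma\Pi). \tag{12}$$

For the last term, write $\sigma-\Pi\sigma\Pi=(I-\Pi)\sigma+\Pi\sigma(I-\Pi)$. Each summand has trace norm at most $(\operatorname{tr}[\sigma(I-\Pi)])^{1/2}$. By (10),
$$\mathbb E|f(\rho,\sigma-\Pi\sigma\Pi)|\le2\delta. \tag{13}$$

The next lemma turns (9) into bounds on the high-variance directions.

**Lemma 7.1.** *Put $T_\theta=Q(s^{-1/2}\sigma_\theta^{\rm hi}s^{-1/2})$. Then:*

*(a) $\|T\|\le\sqrt h\,|T|$ for every $T$ in the range of $Q$;*

*(b) $\mathbb E_\mu|T_\theta|^2\le h$ and $\mathbb E_\mu\Gamma(T_\theta,T_\theta)\le16\beta/\gamma$.*

*Proof.* Let $h_0$ be the maximum of $|Q\phi|^2$ over normalized effects in $\mathcal V$. This set is compact because $s$ is positive definite on the range of $\Pi$.

For a state $\psi\in\mathcal V$, put $\phi=2\int_0^\infty e^{-us}\psi e^{-us}\,du$. Then $\phi\succeq0$ and $s\phi+\phi s=2\psi$. So $\phi$ is a normalized effect, and $\operatorname{tr}T\psi=\langle T,\phi\rangle$ for $T\in\mathcal V$. If $T=QT$, this equals $\langle T,Q\phi\rangle$. Maximizing over $\psi$ gives $\|T\|\le\sqrt{h_0}\,|T|$.

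Now let $\phi\in\mathcal V$ be any normalized effect. By (9), Lemma 7.3(b) and the bound just proved,
$$\gamma|Q\phi|^2\le\Gamma(Q\phi,Q\phi)=\Gamma(Q\phi,\phi)=\operatorname{tr}[(Q\phi)(\bar\sigma_\phi-\bar\sigma)]\le2\sqrt{\beta h_0}+\beta h_0.$$
Taking the maximizing $\phi$ and using $\gamma\ge2\beta$ gives $h_0\le16\beta/\gamma^2=h$. This proves (a). It also shows that
$$|Q\phi|^2\le h,\qquad\Gamma(Q\phi,Q\phi)\le\frac{8\beta}\gamma+\frac{16\beta^2}{\gamma^2}\le\frac{16\beta}\gamma. \tag{14}$$
By scaling, (14) holds for every $\phi\succeq0$ in $\mathcal V$ with $\operatorname{tr}s\phi\le1$. In particular it holds for $\phi=s^{-1/2}\Pi\sigma\Pi s^{-1/2}$.

For every $T\in\mathcal V$,
$$\mathbb E_\mu(\operatorname{tr}T\sigma^{\rm hi})^2=\Gamma(QT,QT)\le\Gamma(T,T)\le\mathbb E_\mu(\operatorname{tr}T\Pi\sigma\Pi)^2.$$
A positive semidefinite quadratic form on $\mathcal V$ is a sum of squares of linear functionals. Its mean at $\sigma^{\rm hi}$ is therefore at most its mean at $\Pi\sigma\Pi$. Apply this to the two forms in (14), composed with $Y\mapsto s^{-1/2}Ys^{-1/2}$, to obtain (b). ∎

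**Step 3: estimating the first term of (12).** Put $\mathcal L(G)=\Pi G\Pi-Q(\Pi G\Pi)$. By (11),
$$\operatorname{tr}G\sigma^{\rm lo}=\operatorname{tr}[\mathcal L(G)(\sigma-\bar\sigma)].$$
Using fresh copies, Alice forms a shadow $\hat\rho$ from $n$ copies and measures $W_A(s)$ on $n$ more, with average $\hat a$. Bob measures $B=\mathcal L(W_B(\hat\rho))$ on $n$ copies, with average $\hat b$. They report
$$\hat f=\hat a+\hat b-\operatorname{tr}\bar\sigma B.$$
Each party has used at most $3n$ copies, all measured singly. With $e_A,e_B$ the centered noise in the two averages,
$$\hat f-f(\rho,s+\sigma^{\rm lo})=e_A+e_B+f(\hat\rho-\rho,\sigma^{\rm lo}).$$

We bound the three terms using
$$\sum_i|\mathcal L(G_i)|^2\le\sum_i\operatorname{tr}(sG_i\Pi G_i)\le\operatorname{tr}\Big(s\sum_iG_i^2\Big)\le d.$$
First, $\mathbb E_\mu e_A^2\le1/n$. Second, Lemma 7.1(a) gives $\|\mathcal L(W_B(\rho))\|\le1+\sqrt h$, so by (4),
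$$\mathbb E_\mu e_B^2\le\frac{(1+\sqrt h)^2}n+\frac{3d}{n^2}.$$
Third, each $\mathcal L(G_i)$ lies in the span of the eigenvectors of $\Gamma$ with eigenvalue at most $\gamma$. By (1) and (3),
$$\mathbb E_\mu f(\hat\rho-\rho,\sigma^{\rm lo})^2\le\frac3n\sum_i\Gamma\big(\mathcal L(G_i),\mathcal L(G_i)\big)\le\frac{3\gamma d}n.$$
By (8), the choice of $n$, and $1/n\le\alpha$, all three bounds are at most $C\delta^2$. Hence
$$\mathbb E|\hat f-f(\rho,s+\sigma^{\rm lo})|\le C\delta. \tag{15}$$

**Step 4: the high-variance term is small.** Call $\theta$ *good* if $|T_\theta|^2\le10h$. By Lemma 7.1(b), this has probability at least $9/10$. Let $z_\theta$ be the sign of $f(\rho_\theta,\sigma_\theta^{\rm hi})$ for good $\theta$, and zero otherwise. Put
$$\Delta=\mathbb E_\mu[z_\theta\,\rho_\theta\otimes\sigma_\theta^{\rm hi}],\qquad\text{so that}\qquad\operatorname{tr}W\Delta=\mathbb E_\mu\big[|f(\rho,\sigma^{\rm hi})|\,1_{\rm good}\big].$$
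Apply (6) with $\pi=\bar\rho\otimes s$, noting that (6) holds for any $\pi\succeq0$ and that $\operatorname{tr}\pi W^2\le1$:
$$(\operatorname{tr}W\Delta)^2\le\sum_{\theta,\theta'}\mu(\theta)\mu(\theta')\,[\rho_\theta,\rho_{\theta'}]_{\bar\rho}\;z_\theta z_{\theta'}\,[\sigma_\theta^{\rm hi},\sigma_{\theta'}^{\rm hi}]_s.$$
By (7), the first three factors are the joint law of the true index and Alice's next outcome. By (11), the last factor is $\operatorname{tr}[T_{\theta'}(\sigma_\theta-\bar\sigma)]$. With $T^\circ_{\theta'}=T_{\theta'}1\{\theta'\text{ good}\}$, we get
$$(\operatorname{tr}W\Delta)^2\le\mathbb E_\mu\big|\operatorname{tr}[T^\circ_{\theta'}(\sigma_\theta-\bar\sigma)]\big|.$$

We bound the right side by Lemma 7.4, with $X=\theta'$ and the observables $T^\circ_{\theta'}$. If $\theta$ and $\theta'$ were independent, it would be at most
$$\big(\mathbb E_\mu\Gamma(T_{\theta'},T_{\theta'})\big)^{1/2}\le4\sqrt{\beta/\gamma}\le4\delta^2.$$
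We have $|T^\circ_{\theta'}|^2\le10h$, and $\|T^\circ_{\theta'}\|^2\le10h^2$ by Lemma 7.1(a). Lemma 7.3(c), applied given $\theta'$, yields
$$\mathbb E_\mu\operatorname{tr}[\sigma_\theta(T^\circ_{\theta'})^2]\le20h+20h^2\chi_1.$$
Also $(\operatorname{tr}\bar\sigma T^\circ_{\theta'})^2\le10h$. The quantity $\nu$ of Lemma 7.4 therefore satisfies $\nu\le70h+40h^2\chi_1$, and $\mathbb E\nu\le Ch$ by (8) and (10). The lemma gives
$$(\operatorname{tr}W\Delta)^2\le4\delta^2+\sqrt\nu\,\Big(2^{-J/2}+\sqrt2\sum_{j=0}^J\sqrt{2^{-j}\chi_{2^j}}\Big).$$
Average over the learning stage, using Cauchy–Schwarz, (10) and $2^{-J}\le\alpha$. By (8),
$$\mathbb E(\operatorname{tr}W\Delta)^2\le4\delta^2+C(J+1)\sqrt{h\alpha}\le C\delta^2.$$
Therefore
$$\mathbb E\big[|f(\rho,\sigma^{\rm hi})|\,1_{\rm good}\big]\le C\delta. \tag{16}$$

Combining (12), (13), (15) and (16), the expected loss is at most $1/10+C\delta/\varepsilon$. This is at most $1/4$ when $\delta$ is a small enough constant multiple of $\varepsilon$. ∎

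### 7.5 Proof of Theorem 5.1

We prove a stronger statement by induction on $k$. Let $W_1,\dots,W_m$ be Hermitian, and put
$$V=\sum_jW_j^2,\qquad\Omega=\bigotimes_{l<k}\Big(\rho_l+\frac In\Big)\otimes\Big(\rho_k+\frac I{2d_k}\Big),\qquad c_k=2\cdot48^{k-1}.$$
The claim is that a protocol with finitely many outcomes and at most $2^{k-1}n$ copies per party estimates all $m$ expectations with total mean squared error at most $c_k\operatorname{tr}(V\Omega)/n$. The theorem follows because $\operatorname{tr}\Omega=\frac32\prod_{l<k}(1+d_l/n)$. The case $k=1$ is Lemma 2.2.

For the induction step, let party 1 be $A$ and let the other parties together be $B$. Write $\sigma=\rho_2\otimes\cdots\otimes\rho_k$ and $\Omega=(\rho_1+I/n)\otimes\Omega'$, so that $\Omega'\succeq\sigma$. Put
$$c=c_{k-1},\qquad t_0=\operatorname{tr}[V(\rho_1\otimes\Omega')],\qquad t_1=\frac1n\operatorname{tr}[V(I\otimes\Omega')].$$
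Expand $W_j=\sum_iF_i\otimes G_{ij}$ and let $A_j=(W_j)_A(\sigma)$.

Party 1 first forms a shadow $\hat\rho$. The other parties apply the induction hypothesis to the family $(G_{ij})$, for which $\sum_{i,j}G_{ij}^2=\operatorname{tr}_AV$. They obtain Hermitian $\tilde A_j$ with
$$\mathbb E\sum_j\|\tilde A_j-A_j\|_F^2\le ct_1.$$

Next, party 1 obtains estimates $\hat a_j$ of $\operatorname{tr}\rho_1\tilde A_j$ from Lemma 2.2 with $\eta=1/n$. The others obtain estimates $\hat b_j$ of $\operatorname{tr}[\sigma(W_j)_B(\hat\rho)]$ from the induction hypothesis. They report $\hat a_j+\hat b_j-\operatorname{tr}\hat\rho\tilde A_j$. As in (2), the error has three parts, and we bound the total second moment of each.

* The product terms $\operatorname{tr}[(\hat\rho-\rho_1)(\tilde A_j-A_j)]$ contribute at most $3ct_1/n$, by (3).
* The Kadison–Schwarz inequality and (4) give $\mathbb E\sum_j(W_j)_B(\hat\rho)^2\preceq V_B(\rho_1)+\frac3n\operatorname{tr}_AV$. So the errors in the $\hat b_j$ contribute at most $c(t_0+3t_1)/n$.
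* We have $\tilde A_j^2\preceq2A_j^2+2(\tilde A_j-A_j)^2$, $\sum_jA_j^2\preceq V_A(\sigma)$ and $\|\rho_1+I/n\|\le2$. So the errors in the $\hat a_j$ contribute at most $[4(t_0+t_1)+8ct_1]/n$.

Since $c\ge2$, these sum to at most $16c(t_0+t_1)/n$. The inequality $(x+y+z)^2\le3(x^2+y^2+z^2)$ gives total error at most $48c\operatorname{tr}(V\Omega)/n$. The number of copies per party at most doubles. ∎

### 7.6 Auxiliary lemmas

**Lemma 7.2 (Minimax).** *Let $\mathcal R$ be a convex set of real functions on a compact metric space, with a common Lipschitz constant. Suppose that for every finitely supported prior, some $r\in\mathcal R$ has mean at most $c$. Then for each $c'>c$, some $r\in\mathcal R$ satisfies $r\le c'$ everywhere.*

*Proof.* Fix $c''\in(c,c')$ and a finite net $\mathcal N$. Suppose the restriction of $\mathcal R$ to $\mathcal N$ misses the open convex set $\{x\in\mathbb R^{\mathcal N}:\max_\theta x_\theta<c''\}$. A separating functional then has nonnegative coordinates. After normalization it is a prior under which every $r$ has mean at least $c''$, a contradiction. So some $r$ is below $c''$ on $\mathcal N$, and it is at most $c'$ everywhere if the net is fine enough. ∎

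In both applications, $\mathcal R$ is convex because protocols can be mixed at random. It is uniformly Lipschitz because the number of copies is bounded and the loss is bounded and uniformly Lipschitz in the state.

**Lemma 7.3.** *Let $P,P_0$ be finite distributions and $g$ a real function. Let $\tau,\tau_0$ be states with $K=\mathrm{KL}(\tau\|\tau_0)$, and let $T$ be Hermitian. Then:*

*(a) $(\mathbb E_Pg-\mathbb E_{P_0}g)^2\le2\,\mathrm{KL}(P\|P_0)\,(\mathbb E_Pg^2+\mathbb E_{P_0}g^2)$;*

*(b) $|\operatorname{tr}T(\tau-\tau_0)|\le2\sqrt{K\operatorname{tr}\tau_0T^2}+K\|T\|$;*

*(c) $\operatorname{tr}\tau T^2\le2\operatorname{tr}\tau_0T^2+2K\|T\|^2$.*

*Proof.* Put $r=\sqrt P-\sqrt{P_0}$, so that $\sum r^2\le\mathrm{KL}(P\|P_0)$. Part (a) follows from $P-P_0=r(\sqrt P+\sqrt{P_0})$ and Cauchy–Schwarz. For (b) and (c), let $P,P_0$ be the laws of a measurement of $T$ on $\tau,\tau_0$, so that $\sum r^2\le K$. Then use $P-P_0=2r\sqrt{P_0}+r^2$ for (b) and $P\le2P_0+2r^2$ for (c). ∎

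**Lemma 7.4 (Decoupling).** *Let a random state $\sigma$ with mean $\bar\sigma$ and a random variable $X$ have a finitely supported joint law. Write $\mathbb E$ for expectation under this law and $\mathbb E_0$ for expectation under the product of its marginals. Put*
$$\chi_q=\mathbb E\,\mathrm{KL}\big(\mathbb E[\sigma^{\otimes q}\mid X]\ \big\|\ \mathbb E\sigma^{\otimes q}\big).$$
*Given Hermitian matrices $T_x$, put $u=|\operatorname{tr}T_X(\sigma-\bar\sigma)|$. Let $Z$ be the outcome of measuring $T_X$ on $\sigma$, minus $\operatorname{tr}T_X\bar\sigma$, and let $\nu=\mathbb EZ^2+\mathbb E_0Z^2$. Then for every integer $J\ge0$,*
$$\mathbb Eu\le\mathbb E_0u+\sqrt\nu\,\Big(2^{-J/2}+\sqrt2\sum_{j=0}^J\sqrt{2^{-j}\chi_{2^j}}\Big).$$

*Proof.* Given $(X,\sigma)$, let $Z_1,Z_2,\dots$ be independent copies of $Z$. Let $M_j$ be the mean of the first $2^j$ of them, and put $a_j=\mathbb E|M_j|-\mathbb E_0|M_j|$. By monotonicity, the relative entropy of the joint law of $(X,Z_1,\dots,Z_q)$ with respect to its law under $\mathbb E_0$ is at most $\chi_q$. Lemma 7.3(a) thus gives $|a_0|\le\sqrt{2\nu\chi_1}$.

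For $j\ge1$, let $U,U'$ be the means of the two halves of the first $2^j$ outcomes, and set
$$g_j=\tfrac12|U|+\tfrac12|U'|-\big|\tfrac12(U+U')\big|.$$
Then $a_{j-1}-a_j=\mathbb Eg_j-\mathbb E_0g_j$ and $0\le g_j\le\frac12|U-U'|$. Since $U$ and $U'$ are conditionally independent with the same mean, $\mathbb Eg_j^2+\mathbb E_0g_j^2\le2^{-j}\nu$. Lemma 7.3(a) gives
$$|a_j-a_{j-1}|\le\sqrt{2\nu\,2^{-j}\chi_{2^j}}.$$
Summing over $j$ bounds $a_J$. Finally, $\mathbb Eu\le\mathbb E|M_J|$ by Jensen's inequality, and $\mathbb E_0|M_J|\le\mathbb E_0u+\sqrt{2^{-J}\nu}$. ∎

**Lemma 7.5.** *For even $m$, there are traceless Hermitian $R_1,\dots,R_m$ on $\mathbb C^m$ with $R_j^2=I$ and $\sum_j(\operatorname{tr}R_j\psi)^2\le80$ for every state $\psi$.*

*Proof.* Take independent Haar conjugates of a traceless diagonal sign matrix. For a fixed unit vector $v$, put $x_j=v^*R_jv$. Then $x_j^2$ has the $\mathrm{Beta}(1/2,m/2)$ law, so $\mathbb Ex_j^{2r}\le(2r-1)!!\,m^{-r}$. Comparison with a Gaussian gives $\mathbb Ee^{mx_j^2/4}\le\sqrt2$, and hence
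$$\Pr\Big(\sum_jx_j^2>20\Big)\le2^{m/2}e^{-5m}.$$
The unit sphere has a $1/4$-net of at most $9^{2m}$ points, and $9^{2m}2^{m/2}e^{-5m}<1$. So some choice has $\sum_jx_j^2\le20$ throughout the net. The norm of a Hermitian matrix is at most twice the largest absolute value of its quadratic form on the net. Therefore $\|\sum_ja_jR_j\|\le2\sqrt{20}$ for every real unit vector $a$, which gives the claim. ∎
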